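# The Kolmogorov distance for Beta matrices and universality in total variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf B_n$ be the Beta matrix of two independent Gaussian samples of dimension $p$ and sizes $n$ and $N$. We prove that the Kolmogorov distance between its empirical spectral distribution function and Wachter's law is
$$\frac1{\pi p}\sqrt{\frac2\beta}\Big(\log p-\frac34\log\log p+O(1)\Big),$$
where $\beta=1$ for real data, $\beta=2$ for complex data, and the random term $O(1)$ has bounded moments. The case $\max\{n,N\}<p<n+N$ is included. More generally, we prove the Fyodorov–Hiary–Keating asymptotics, up to bounded order, for the counting function and the characteristic polynomial of the Jacobi, Laguerre and Hermite $\beta$-ensembles. These results rest on a strong form of bulk universality. Among $M$ eigenvalues, any $o(M)$ consecutive unfolded gaps have asymptotically the same law, in total variation, as in the circular ensemble. For a positive proportion of all the gaps, the two laws are mutually contiguous.

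## 1. Introduction

Many procedures of multivariate analysis depend only on the eigenvalues of a matrix built from two sample covariance matrices. In large dimensions they are analyzed by replacing the empirical distribution of these eigenvalues with a deterministic law. This paper determines the size of the resulting error.

Let $\mathbf X_n$ and $\mathbb X_N$ be independent $p\times n$ and $p\times N$ matrices with i.i.d. standardized entries. Put $\mathbf S_n=n^{-1}\mathbf X_n\mathbf X_n^*$ and $\mathbf T_N=N^{-1}\mathbb X_N\mathbb X_N^*$. For $\alpha_n>0$ the Beta matrix is
$$\mathbf B_n=\mathbf S_n(\mathbf S_n+\alpha_n\mathbf T_N)^{-1}.$$
Its empirical spectral distribution function (ESDF) is denoted by $F^{\mathbf B_n}$. Bai, Hu, Pan and Zhou [4] showed that $F^{\mathbf B_n}$ converges to Wachter's law [27] even when both sample covariance matrices are singular. They also proved a central limit theorem for linear spectral statistics. In their Remark 1.7 they list the convergence rate of the ESDF as a missing result.

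Let $F_0$ be the limit in [4, Theorem 1.1], evaluated at the parameters $\alpha_n$, $p/n$ and $p/N$, and put
$$\Delta_n=\sup_x|F^{\mathbf B_n}(x)-F_0(x)|.$$
This is the Kolmogorov–Smirnov statistic for the hypothesis that two populations have the same covariance matrix. It also bounds the error of every linear spectral statistic whose test function has bounded variation. Write
$$\mathfrak m_M=\sqrt{2/\beta}\,\Big(\log M-\frac34\log\log M\Big).$$

**Theorem 1.1 (Convergence rate of the ESDF).** *Assume that:*

(i) *the entries are standard Gaussian, either all real ($\beta=1$) or all complex ($\beta=2$);*

(ii) *$p/n\to y$ and $p/N\to Y$, where $y,Y\in(0,\infty)\setminus\{1\}$ and $yY<y+Y$.*

*Then for every $k\ge1$,*
$$\limsup_{p\to\infty}\mathbb E\,|\pi p\Delta_n-\mathfrak m_p|^k<\infty .$$
*Moreover, $\operatorname{Var}\Delta_n\asymp p^{-2}$.*

**Remark 1.2.** The study of such rates goes back to Bai [3]. A local law for Beta matrices is due to Erdős and Farrell [13]. Haikin, Zamir and Gavish [17] studied $\Delta_n$ numerically and hypothesized that its variance decays like $p^{-2b}$ for an unknown exponent $b$. Theorem 1.1 gives $b=1$ for this ensemble.

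Theorem 1.1 comes from a result for all $\beta>0$. By a *classical ensemble* we mean points $\lambda_1<\dots<\lambda_M$ with density proportional to
$$\prod_{i<j}(\lambda_j-\lambda_i)^\beta\prod_je^{-\beta MV(\lambda_j)/2},$$
in one of the following three cases.

| Ensemble | Domain | $V(x)$ | $q(x)$ | $c_0$ |
|---|---|---|---|---|
| Jacobi | $(0,1)$ | $-a\log x-b\log(1-x)$ | $x(1-x)$ | $a+b+2$ |
| Laguerre | $(0,\infty)$ | $x-a\log x$ | $x$ | $1$ |
| Hermite | $\mathbb R$ | $x^2/2$ | $1$ | $1$ |

The parameters $a,b$ may vary with $M$ in a compact subset of $(0,\infty)$. The equilibrium distribution $F$ is supported on an interval $[t_l,t_r]$ inside the domain, with density $c_0\sqrt{(t_r-x)(x-t_l)}/(2\pi q(x))$. For $\Im z>0$ define
$$L(z)=\sum_j\log(z-\lambda_j)-M\int\log(z-t)\,dF(t).$$
At real points other than the $\lambda_j$ we take limits from above. Then $\Re L$ is the centered logarithm of the modulus of the characteristic polynomial, and
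$$\Im L(x)=-\pi\big(\#\{j:\lambda_j\le x\}-MF(x)\big).\tag{1.1}$$

**Theorem 1.3.** *Fix $\beta>0$, $\nu>0$ and $\varsigma\in\{1,\mathrm i,-\mathrm i\}$. Let $I\subset[t_l,t_r]$ be an interval of length at least $\nu$. If $\varsigma=1$ and $\beta>72$, assume also that $I\subset[t_l+\nu,t_r-\nu]$. Then, for each classical ensemble and every $k\ge1$,*
$$\limsup_{M\to\infty}\mathbb E\,\Big|\sup_{x\in I}\Re\big(\varsigma L(x)\big)-\mathfrak m_M\Big|^k<\infty .$$

**Remark 1.4.** This expansion was predicted by Fyodorov, Hiary and Keating [15] for unitary matrices, and by Fyodorov and Simm [16] for the GUE. For circular ensembles, after [1, 21], tightness was proved by Chhaibi, Madaule and Najnudel [9], and convergence in law by Paquette and Zeitouni [22]. Our proof uses the theorem of [9].

On the real line, the leading term was obtained in [10, 19] for $\beta=2$, and by Bourgade, Lopatto and Zeitouni [7] for general $\beta$. Augeri and Zeitouni [2] obtained the second-order term for the characteristic polynomial of tridiagonal models, which include the Hermite ensemble. To our knowledge, an error of bounded order was not known for any of the three classical ensembles, even for the GUE.

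The *circular ensemble* consists of $M$ points of $\mathbb R/\mathbb Z$ with density proportional to $\prod_{i<j}|\sin\pi(\lambda_i-\lambda_j)|^\beta$. We lift it to an increasing sequence with $\lambda_{j+M}=\lambda_j+1$. The labels are chosen so that $M^{-1}\sum_{j=1}^M(M\lambda_j-j)\in[0,1)$. This average is then uniform and independent of the gaps, and the law of the gaps is invariant under shifts of the labels. For this ensemble we put $F(x)=x$.

In every ensemble the *unfolded* points are $\xi_j=MF(\lambda_j)$. Let $P_{j,k}$ be the law of $(\xi_{j+i}-\xi_j)_{1\le i\le k}$ in a classical ensemble. Let $Q_k$ be the corresponding law in the circular ensemble with the same $M$ and $\beta$.

**Theorem 1.5 (Universality in total variation).** *Fix $\beta>0$ and $\nu>0$. The following hold uniformly for $\nu M\le j\le(1-\nu)M$.*

(i) *If $k=o(M)$, then $d_{\rm TV}(P_{j,k},Q_k)\to0$.*

(ii) *There are $c,C>0$ such that, for $k\le cM$ and every Borel set $A\subset\mathbb R^k$,*
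$$P_{j,k}(A)\le C\,Q_k(A)^c+CM^{-c},\qquad Q_k(A)\le C\,P_{j,k}(A)^c+CM^{-c}.$$

**Remark 1.6.** The usual bulk universality theorems, such as [6, 14, 26], concern weak convergence of a fixed number of gaps or of correlation functions. Theorem 1.5 applies to every statistic of $o(M)$ gaps. The changes of variables in [5, 24] compare whole ensembles on the line with one another, but they do not relate an interval with soft edges to the circle.

Our method is to exchange a block of particles between two ensembles. Its ingredients are a four-function Prékopa–Leindler inequality (compare [11]) and a discrete form of the localization formula for the half-Laplacian [20]. It is related in spirit to Pfister's argument [23] and to cluster swapping [25].

**Remark 1.7.** We do not identify a limit law for the bounded term in Theorems 1.1 and 1.3. We also do not treat non-Gaussian entries, or the hard edges $y=1$ and $Y=1$.

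Section 2 sets up the comparison and states two key lemmas. Section 3 derives the theorems from them. The two lemmas are proved in Section 4, and Section 5 contains auxiliary results.

## 2. Framework of the proofs

Throughout, $M$ is large and $\|\cdot\|_k$ is the $L^k$ norm. Constants $c,C$ may depend on $\beta$, $\nu$ and the range of $a,b$. Put $\delta=\min\{\beta,2\}/4$, and fix $\varepsilon>0$ small enough in terms of $\beta$.

For a classical ensemble let
$$s(z)=\frac1M\sum_j\frac1{z-\lambda_j},\qquad m(z)=\int\frac{dF(t)}{z-t}.$$
For the circular ensemble let $V=0$, $q=1$, $m=-\mathrm i\pi$, and
$$s(z)=\frac\pi M\sum_{j=1}^M\cot\pi(z-\lambda_j),\qquad L(z)=\sum_{j=1}^M\log\big(1-e^{2\pi \mathrm i(z-\lambda_j)}\big).$$
In all cases $L'=M(s-m)$ in the upper half-plane.

A *window* consists of the labels $j_0+j$, $|j|\le3K$, where
$$(\log M)^{4/\varepsilon}\le K\le c_1d.$$
Here $d=\min\{j_0,M-j_0\}$ for a classical ensemble, and $d=M$ on the circle.

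Let $g$ be the inverse function of $MF$. By the formula for the density, $g$ is analytic in a disc $|u-j_0|\le cd$, and there
$$g'(j_0)\asymp M^{-2/3}d^{-1/3},\qquad |g'(u)/g'(j_0)-1|\le C|u-j_0|/d.\tag{2.1}$$
We choose $c_1$ so small that, for $|u-j_0|\le10K$, the last bound is at most $1/2$, $|\Im g(u)|\le1$, and $t_l<\Re g(u)<t_r$ in the classical case. On this disc $g$ is injective and $\Im g(u)\asymp g'(j_0)\Im u$. Put $z_0=g(j_0+\mathrm iK)$.

We center the particles of the window by setting
$$\tau=\frac1K\sum_{2K<j\le3K}(\xi_{j_0+j}-j),\qquad x_j=\xi_{j_0+j}-\tau,\qquad h_j=x_j-j.$$
The *core* is $x^\circ=(x_j)_{|j|\le K}$. The *environment* $\omega$ consists of all particles except those with labels $j_0+j$, $|j|\le2K$. On the circle, labels are taken modulo $M$, and $\omega$ is taken modulo rotations. Let $\rho_\omega$ be the conditional density of $(x_j)_{|j|\le2K}$ given $\omega$. We use it only for environments compatible with condition (a) below, where it exists.

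The function $U(u)=\int_{-3K}^{3K}\log|u-t|\,dt$ is convex on $(-3K,3K)$. Its derivative $\log\frac{3K+u}{3K-u}$ is analytic for $|u|<3K$. Define
$$\mathcal E(u)=Mg'(\tau+u)\big(s-\tfrac12V'\big)\big(g(\tau+u)\big)-\sum_{|j|\le3K}\frac1{u-x_j}+U'(u).$$
For $1\le w\le K^\varepsilon$, let $G_w$ be the event that the following hold.

(a) $|h_j|\le K^{3\varepsilon}$ for $|j|\le3K$. In the classical case, also $|\tau-j_0|\le K^{3\varepsilon}$.

(b) $|\sum_{j\in I}h_j|\le wK(|I|/K)^{7/8}$ for every interval $I$ of integers in $[-3K,3K]$.

(c) $|\mathcal E(u)|\le w/K$ for complex $|u|\le5K/2$.

(d) $\sum_{|j|\le7K/4}(x_{j+1}-x_j)^{-2}\le K^{2-\delta}$.

Under (a) the poles of $\mathcal E$ cancel, so it is analytic for $|u|<2.9K$. The event $G_w$ is determined by $(\omega,x)$. Finally, define the following function of the core:
$$\ell(u)=\sum_{|j|\le K}\log\frac{u-x_j}K-\int_{-K}^K\log\frac{u-t}K\,dt .$$

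**Lemma 2.1.** *Every window has the following properties.*

(i) *There is a random variable $W\ge1$ such that $\|W\|_k\le C\sqrt k$ and $\|L(z_0)\|_k\le C\sqrt k\log(M/K)$ for all $k\geq1$. On the event $\max\{W,|L(z_0)|\}\le K^\varepsilon$, conditions (a)–(c) hold with $w=W$, we have $|\tau-j_0|\le W+|L(z_0)|$, and*
$$|L(g(\tau+u))-L(z_0)-\ell(u)|\le W\qquad(|u|\le K/2,\ \Im u\ge0).\tag{2.2}$$

(ii) $\mathbb P(G_w^c)\le Ce^{-cw^2}+CK^{-c}$.

(iii) *Suppose $K=o(M)$ and $d\ge\nu M$. Divide the labels $|j|\le3K$ into a fixed number $J$ of consecutive blocks whose sizes differ by at most one. Then the vector of block averages of $h$ converges in law, and the limit depends only on $\beta$ and $J$.*

Now take two windows with the same $K$, in any two ensembles with the same $\beta$. Quantities belonging to the second window carry a prime.

Fix a smooth function $\vartheta$ equal to $\pi$ on $[-1,1]$ and to $0$ outside $[-3/2,3/2]$. Put $\sigma_j=\cos\vartheta(j/K)$ and
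$$D_j=\frac{x_j-x_j'}2,\qquad \hat x_j=\frac{x_j+x_j'}2+\sigma_jD_j,\qquad \hat x_j'=\frac{x_j+x_j'}2-\sigma_jD_j.\tag{2.3}$$
This operation exchanges the two cores and leaves both environments unchanged. For a vector $v$ write $\|v\|_*=K^{-1}\max_I|\sum_{j\in I}v_j|$, where $I$ runs over intervals.

**Lemma 2.2.** *If $(\omega,x)\in G_w$ and $(\omega',x')\in G_w'$, then*
$$\rho_\omega(\hat x)\,\rho'_{\omega'}(\hat x')\ge\exp\big(-Cw\|D\|_*-CK^{-c}\big)\,\rho_\omega(x)\,\rho'_{\omega'}(x').$$

Subtracting a fixed constant $t$ from $\tau$ adds $t$ to every $h_j$. The proofs of both lemmas are unaffected, except that the constants then depend on $t$.

We record two consequences. By (b), $\|D\|_*\le Cw$. Let $A$ be a Borel set of cores. For fixed $\omega,\omega'$, apply Lemma 5.1 to
$$f_1=\rho_\omega1_{G_w},\quad f_2=\rho'_{\omega'}1_{G_w'}1_A,\quad f_3=e^{Cw^2}\rho_\omega1_A,\quad f_4=\rho'_{\omega'}.$$
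Integrating over the environments gives, for every event $E$ determined by $\omega$,
$$\mathbb P(E\cap G_w)\;\mathbb P'(x'^\circ\in A,\,G_w')\le e^{Cw^2}\,\mathbb P(E,\,x^\circ\in A).\tag{2.4}$$

Next suppose that the first ensemble contains $R$ disjoint windows, with good events $G_{w,r}$. Apply (2.4) to the $r$th window, where $E$ is the event that none of the first $r-1$ cores lies in $A$. The events on the right-hand side are disjoint. Summing over $r$ gives
$$\Big(\mathbb P(\text{no core lies in }A)-\max_r\mathbb P(G_{w,r}^c)\Big)\,\mathbb P'(x'^\circ\in A,\,G_w')\le\frac{e^{Cw^2}}R.\tag{2.5}$$

## 3. Proofs of the theorems

### 3.1. Proof of Theorem 1.5

Take $j_0=j$ and $K=\max\{k,\lceil\sqrt M\rceil\}$ in both ensembles. The vector in the theorem is a function of the core, so it suffices to compare the laws of the cores.

By (2.4) and Lemma 2.1(ii), for $C\le w\le K^\varepsilon$,
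$$\mathbb P'(x'^\circ\in A)\le2e^{Cw^2}\mathbb P(x^\circ\in A)+Ce^{-cw^2}+CK^{-c}.$$
Choose $w^2$ to be the smaller of $K^{2\varepsilon}$ and a small multiple of $-\log\mathbb P(x^\circ\in A)$. If this makes $w<C$, the assertion is trivial. Since the ensembles can be interchanged, (ii) follows.

For (i) we make $\|D\|_*$ small by conditioning both ensembles on the same noisy observation of their block averages. Fix $w$ and $J$, and let $S(h)\in\mathbb R^J$ be the vector of block averages of $h$.

Let $\phi$ be the centered Gaussian density on $\mathbb R^J$ with covariance $J^{1/2}\mathbf I$. Let $\phi_0$ be its restriction to the vectors whose partial sums are all at most $wJ^{3/4}$ in modulus. Kolmogorov's inequality gives $\int\phi_0\ge1-w^{-2}$.

Fix $v\in\mathbb R^J$. Suppose that $G_w$ and $G_w'$ hold and that $\phi_0(v-S(h))\phi_0(v-S(h'))>0$. Then the partial sums of $S(D)$ are at most $wJ^{3/4}$ in modulus. Using (b) for incomplete blocks, we obtain
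$$\|D\|_*\le CwJ^{-1/4}+o(1).$$

By (b) we also have $|S_i(D)|\le CwJ^{1/8}$. Let $\sigma^{(i)}$ be any value taken by $\sigma$ on the $i$th block. Summation by parts gives $|S_i(\sigma D)-\sigma^{(i)}S_i(D)|\le CwJ^{-7/8}$. Since $|\sigma^{(i)}|\le1$,
$$J^{-1/2}\big(|S(\sigma D)|^2-|S(D)|^2\big)\le Cw^2J^{-1/4}.$$
By the parallelogram identity, the left side is the decrease of $\log[\phi(v-S(h))\phi(v-S(h'))]$ under the operation (2.3).

Define
$$\mathsf p(v)=\mathbb E\,\phi(v-S(h)),\quad \mathsf p_A(v)=\mathbb E[1_A\,\phi(v-S(h))],\quad \mathsf p_0(v)=\mathbb E[1_{G_w}\phi_0(v-S(h))],$$
and, for the second ensemble,
$$\mathsf p'(v)=\mathbb E'\phi(v-S(h')),\qquad\mathsf p'_{0,A}(v)=\mathbb E'[1_A1_{G_w'}\phi_0(v-S(h'))].$$
Repeat the proof of (2.4), with the weight $\phi_0$ inserted in $f_1,f_2$ and the weight $\phi$ in $f_3,f_4$. This gives
$$\mathsf p_0\,\mathsf p'_{0,A}\le e^\Theta\,\mathsf p_A\,\mathsf p',\qquad\Theta=Cw^2J^{-1/4}+o(1).$$
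Since $\mathsf p'_{0,A}\le\mathsf p'$, it follows that
$$\begin{aligned}e^\Theta\,\mathbb P(x^\circ\in A)&\ge\int\mathsf p'_{0,A}-\int(\mathsf p'-\mathsf p_0)_+\\&\ge\mathbb P'(x'^\circ\in A)-\mathbb P(G_w^c)-\mathbb P'(G_w'^c)-2w^{-2}-\int|\mathsf p-\mathsf p'|.\end{aligned}$$

The last integral tends to zero by Lemma 2.1(iii) and Scheffé's lemma. All the bounds are uniform in $A$. Letting $M\to\infty$, then $J\to\infty$, then $w\to\infty$ proves (i). The sequence $j=j(M)$ was arbitrary, so the convergence is uniform in $j$. $\square$

### 3.2. Proof of Theorem 1.3

Write $X=\sup_I\Re(\varsigma L)$. For a window put
$$\mathcal M=\sup_{-K/2\le u\le K/2}\Re(\varsigma\ell(u)),$$
which is a function of the core.

*Step 1: one window.* We claim that every window satisfies
$$\mathbb P(\mathcal M>\mathfrak m_K+t)\le Ce^{-ct^{1/4}}+CK^{-c}\qquad(1\le t\le K^{\varepsilon/4}).\tag{3.1}$$

We may assume that $t$ is large. Let $R=\lceil e^{\sqrt t}\rceil$, and take $R$ disjoint windows in a circular ensemble of size $7RK$. Use Lemma 2.1(i) with $k=\log R$, together with Lemma 5.5. With probability at least $3/4$, every one of these windows has $W+|L(z_0)|\le Ct^{3/4}$, and
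$$\sup\Re(\varsigma L)\le\mathfrak m_{7RK}+C\le\mathfrak m_K+C\sqrt t.$$
By (2.2), no core then lies in $A=\{\mathcal M>\mathfrak m_K+t\}$.

Now apply (2.5) with $w=t^{1/8}$, taking the given window as the second one. Adding the bound of Lemma 2.1(ii) gives (3.1).

*Step 2: the upper tail.* Put $\mathfrak b=(\frac16-\frac1{3\beta})_+$ if $\varsigma=1$, and $\mathfrak b=0$ otherwise. Then $\mathfrak b<\sqrt{2/\beta}$, unless $\varsigma=1$ and $\beta>72$. Let $B$ be a large constant, and let $C\le t\le(\log M)^2$.

Consider the points $x\in I$ with $M\min\{F(x),1-F(x)\}\ge(\log M)^B$. Cover them by intervals $g([j_0-K/4,j_0+K/4])$ belonging to windows with $K=\lfloor c_1d\rfloor$. For each value of $l=\lfloor\log(M/d)\rfloor$, boundedly many windows suffice. We have
$$\mathfrak m_M-\mathfrak m_K\ge\big(\sqrt{2/\beta}-o(1)\big)\,l.$$

For such a window, $\Im z_0$ and the distance from $z_0$ to the nearer edge are both of order $e^{-2l/3}$. Lemma 5.3(i) therefore gives
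$$\Re(\varsigma L(z_0))\le\mathfrak b\,l+X_0,\qquad\|X_0\|_k\le C_k\sqrt{1+l}.$$
By (2.2), outside an event of probability $CK^{-c}$, the supremum of $\Re(\varsigma L)$ on the interval is at most $\mathcal M+\mathfrak b\,l+X_0+W$.

If this exceeds $\mathfrak m_M+t$, then one of $\mathcal M-\mathfrak m_K$, $X_0$ and $W$ exceeds $c(l+t)$. The same is true when $\varsigma=1$ and $\beta>72$, because $l$ is then bounded. By (3.1) and Markov's inequality, the sum of these probabilities over all the windows is at most
$$C_kt^{-k}+C(\log M)^{-cB}$$
for every $k$.

The remaining points of $I$, if there are any, lie in $O((\log M)^B)$ of the intervals of Lemma 5.4. By Lemmas 5.2–5.4, on each of these intervals
$$\sup\Re(\varsigma L)\le\mathfrak b\log M+X_0,\qquad\|X_0\|_k\le C_k\sqrt{\log M}.$$
So the probability of exceeding $\mathfrak m_M$ there is smaller than any power of $1/\log M$.

Since $B$ is arbitrary, $\mathbb P(X>\mathfrak m_M+t)\le C_kt^{-k}$ for $t\le(\log M)^2$ and every $k$. To handle larger values, cover $[t_l,t_r]$ by $O(M)$ intervals from Lemma 5.4. Lemma 5.2 with $k=\log M$ shows that $\|X_+\|_k\le C_k(\log M)^{3/2}$ for each fixed $k$. The Cauchy–Schwarz inequality now shows that all moments of $(X-\mathfrak m_M)_+$ are bounded.

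*Step 3: the lower tail.* Take a window in a circular ensemble of size $\lceil K/c_1\rceil$. By rotation invariance, the supremum of $\Re(\varsigma L)$ over the circle equals its supremum over $g([j_0-K/4,j_0+K/4])$ with probability at least $c_1/4$. By Lemmas 5.5 and 2.1, there is a constant $C_1$ such that
$$\mathbb P'(\mathcal M'\ge\mathfrak m_K-C_1,\,G_w')\ge c\qquad(C_1\le w\le K^\varepsilon).\tag{3.2}$$

Let $C\le t\le(\log M)^{3/2}$ and $R=\lceil e^{\sqrt t}\rceil$. In the classical ensemble, place $R$ disjoint windows with $K\asymp M/R$ in the middle third of the interval $MF(I)$. By (2.5) with $w=t^{1/8}$, one of them has $\mathcal M\ge\mathfrak m_K-C_1$, except with probability $Ce^{-ct^{1/4}}+CM^{-c}$.

By Lemma 2.1(i), all of them satisfy $W+|L(z_0)|\le Ct^{3/4}$, except with probability $1/R$. Off these exceptional events, (2.2) gives
$$X\ge\mathfrak m_K-Ct^{3/4}\ge\mathfrak m_M-t.$$

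For $t>(\log M)^{3/2}$, bound $X$ from below by the average of $\Re(\varsigma L)$ over $I$. Deforming $I$ to a semicircle and using Lemma 5.2 shows that this average has bounded moments. Thus $\mathbb P(X<\mathfrak m_M-t)\le C_kt^{-k}$ for all $t\ge1$. $\square$

### 3.3. Proof of Theorem 1.1

Changing $\alpha_n$ applies the same increasing map to the eigenvalues and to the law $F_0$, so it does not change $\Delta_n$. Take $\alpha_n=N/n$.

The eigenvalues of $\mathbf B_n$ are then those of $\mathbf C\mathbf C^*$, where $\mathbf C$ is a $p\times n$ corner of a Haar orthogonal or unitary matrix of order $n+N$. There are $(p-n)_+$ zeros and $(p-N)_+$ ones. The other $M=p-(p-n)_+-(p-N)_+$ eigenvalues form a Jacobi ensemble with
$$a=\frac{|n-p|+1-2/\beta}M,\qquad b=\frac{|N-p|+1-2/\beta}M.$$
This is the classical law of the CS decomposition; see [12]. Assumption (ii) gives $M\asymp p$ and $a\asymp b\asymp1$.

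The atoms of $pF_0$ match the zeros and ones exactly. The density of its continuous part is
$$\frac{\sqrt{\big(4nNt(1-t)-((n-p)(1-t)+(N-p)t)^2\big)_+}}{2\pi t(1-t)}.$$
This is $M$ times the Jacobi equilibrium density with parameters $|n-p|/M$ and $|N-p|/M$. The equilibrium density is Lipschitz in $(a,b)$ for the $L^1$ norm. Hence (1.1) gives
$$\pi p\Delta_n=\sup_{[t_l,t_r]}|\Im L|+O(1),$$
with a deterministic bound on the error. The moment bound, and with it the upper bound on the variance, follows from Theorem 1.3 with $\varsigma=\pm\mathrm i$.

It remains to bound the variance from below. Take $j_0=\lfloor M/2\rfloor$ and $K=\lfloor c_1j_0\rfloor$. For $\varsigma=-\mathrm i$ we have $\mathcal M\le\pi(\max_{|j|\le K}h_j+1)$ under (a). So (3.2) shows that the circular window has $\pi\max_{|j|\le K}h_j'\ge\mathfrak m_K-C$ with probability bounded below.

Subtract a fixed constant $t$ from $\tau'$, and apply (2.4) with $E=\{\tau-j_0\ge-C\}$ and $w$ large depending on $t$. By Lemma 2.1, $\mathbb P(E)\ge3/4$ for a suitable $C$. We obtain
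$$\liminf\mathbb P(\pi p\Delta_n\ge\mathfrak m_p+\pi t-C)>0\qquad\text{for every fixed }t,$$
where $C$ does not depend on $t$. The variables $\pi p\Delta_n-\mathfrak m_p$ are tight, so their variances are bounded away from zero. $\square$

## 4. Proofs of Lemmas 2.1 and 2.2

### 4.1. Definitions and two basic estimates

Assume (a) and (b). Taylor expansion and summation by parts give, for every interval $I\subset[-3K,3K]$,
$$\Big|\sum_{j\in I}\varphi(x_j/K)-\int_I\varphi(t/K)\,dt\Big|\le Cw\|\varphi\|_{C^2}.\tag{4.1}$$
The norm is taken on a neighborhood of $I/K$.

Next write the conditional density, on ordered configurations, as
$$\rho_\omega(x)=\prod_{-3K\le i<j\le3K}(x_j-x_i)^\beta\,\exp\Big(-\beta\sum_{|j|\le2K}U(x_j)+\Psi(x)\Big).\tag{4.2}$$
Differentiating the joint density, including the Jacobian of the unfolding, gives
$$\partial_j\Psi=\beta\,\mathcal E(x_j)+\Big(1-\frac\beta2\Big)\frac{g''}{g'}(\tau+x_j).$$
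In particular $\Psi$ extends smoothly across collisions.

Suppose that $x$ satisfies (a)–(c). Let $v$ be supported on $|j|\le2K$, with $|v_j|\le2K^{3\varepsilon}$ and $\|v\|_*\le Cw$. We claim that
$$|\Psi(x+v)-\Psi(x)|\le Cw\|v\|_*+CK^{-c}.\tag{4.3}$$

Indeed, $\mathcal E(u)$ depends on the moving particles only through $\sum_j\mathcal R(u,x_j)$, where
$$\mathcal R(u,t)=\partial_u\log\frac{g(\tau+u)-g(\tau+t)}{u-t}.$$
On the circle the numerator is replaced by $\sin(\pi(u-t)/M)$. By (2.1), $\mathcal R$ is analytic and $O(1/K)$ for $|u|,|t|\le4K$.

Taylor expansion and summation by parts therefore show that (c) holds, with $Cw$ in place of $w$, along the segment from $x$ to $x+v$. Cauchy's estimate gives $|\mathcal E'|\le Cw/K^2$ for $|u|\le9K/4$. The function $g''/g'$ satisfies the same bounds as $\mathcal E$.

In $\sum_jv_j\partial_j\Psi$ we may thus replace the argument of $\mathcal E$ and of $g''/g'(\tau+\cdot)$ by $j$, at a total cost $CwK^{6\varepsilon-1}$. A further summation by parts proves (4.3).

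### 4.2. Proof of Lemma 2.2

We compare the three factors in (4.2).

The numbers $\hat x_j,\hat x_j'$ lie between $x_j$ and $x_j'$ and have the same sum. By convexity,
$$U(\hat x_j)+U(\hat x_j')\le U(x_j)+U(x_j').$$
The displacements are $\pm(\sigma-1)D$, and $\|(\sigma-1)D\|_*\le C\|D\|_*$. So (4.3) controls the changes of $\Psi$ and $\Psi'$.

It remains to treat the Vandermonde factors. Put $\vartheta_j=\vartheta(j/K)$ and $k_{ij}=2-2\cos(\vartheta_i-\vartheta_j)$. Then
$$(\sigma_jD_j-\sigma_iD_i)^2\le|e^{\mathrm i\vartheta_j}D_j-e^{\mathrm i\vartheta_i}D_i|^2=(D_j-D_i)^2+k_{ij}D_iD_j.$$
Writing each product as a difference of two squares, we obtain for $i<j$
$$(\hat x_j-\hat x_i)(\hat x_j'-\hat x_i')\ge(x_j-x_i)(x_j'-x_i')(1-e_{ij}),\tag{4.4}$$
where
$$e_{ij}=\frac{k_{ij}D_iD_j}{(x_j-x_i)(x_j'-x_i')}.$$
Note that $k_{ij}=K^{-2}(j-i)^2\chi(i/K,j/K)$ for a fixed smooth function $\chi$.

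First consider the pairs with $j-i\le4K^{3\varepsilon}$. If $k_{ij}\ne0$, then $|i|\le7K/4$. By (a), (d) and the Cauchy–Schwarz inequality, the sum of $|e_{ij}|$ over these pairs is at most
$$CK^{15\varepsilon-2}\sum_{|i|\le7K/4}\frac1{(x_{i+1}-x_i)(x'_{i+1}-x'_i)}\le CK^{15\varepsilon-\delta}.$$

For the other pairs, (a) shows that the denominator of $e_{ij}$ is $(j-i)^2(1+O(K^{3\varepsilon}/(j-i)))$ and is at least $(j-i)^2/4$. Altogether, $\sum e_{ij}^2\le K^{-c}$, and
$$\sum_{i<j}e_{ij}=\frac1{2K^2}\sum_{i,j}\chi(i/K,j/K)D_iD_j+O(K^{-c}).$$
Summation by parts in both variables bounds the main term by $C\|D\|_*^2\le Cw\|D\|_*$.

In particular, the right side of (4.4) is positive. The two factors on its left side have a positive sum, so both are positive. Hence $\hat x$ and $\hat x'$ are ordered. Multiplying (4.4) over all pairs completes the proof. $\square$

### 4.3. Proof of Lemma 2.1

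#### 4.3.1. The estimates in part (i)

Put $Z(u)=\frac d{du}L(g(j_0+u))$. By Lemma 5.2 and (2.1), $\|Z(u)\|_k\le C\sqrt k/\Im u$ for $|u|\le10K$. Define
$$W_0=\sup_{|u|\le5K,\ \Im u>0}(\Im u)^{1+\varepsilon}K^{-\varepsilon}|Z(u)|.$$
Apply the mean value inequality to $|Z|^k$ on discs of radius $\Im u/2$. This gives
$$W_0^k\le C^k\int_{|u|\le8K,\ \Im u>0}\big(|Z(u)|\,\Im u\big)^k(\Im u/K)^{\varepsilon k}\,\frac{d^2u}{(\Im u)^2}.$$
Taking expectations with $k\ge2/\varepsilon$ shows that $\|W_0\|_k\le C\sqrt k$.

We let $W$ be a large constant multiple of $1+W_0$. The bound on $L(z_0)$ follows from Lemma 5.2, since $\Im z_0\ge cK/M$. From now on we work on the event in (i).

Integrating $Z$ gives
$$|L(g(j_0+u))-L(z_0)|\le CW_0(K/\Im u)^\varepsilon.$$
For real $u$ put
$$\mathcal N(u)=-\frac1\pi\Im\big(L(g(j_0+u))-L(z_0)\big)=\max\{j:\xi_{j_0+j}\le j_0+u\}-u-\theta.$$
Here $\theta$ does not depend on $u$, and $|\theta|\le|L(z_0)|+C$. On the circle this follows from our labeling, because $\Im L$ has mean zero over a period.

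Deforming a real interval $I\subset[-5K,5K]$ to a semicircle, we find
$$\Big|\int_I\mathcal N\Big|\le CW_0K^\varepsilon|I|^{1-\varepsilon}.\tag{4.5}$$
The function $\mathcal N(u)+u$ is nondecreasing. So (4.5) with $|I|=1$ gives $|\mathcal N|\le CK^{2\varepsilon}$ on $[-4K,4K]$.

Put $\tilde h_j=\xi_{j_0+j}-j_0-j+\theta+\frac12$. At the $j$th particle, $\mathcal N$ jumps from $-\tilde h_j-\frac12$ to $-\tilde h_j+\frac12$. Hence $|\tilde h_j|\le CK^{2\varepsilon}$ for $|j|\le3K$. The function $\mathcal N^2/2$ has derivative $-\mathcal N$ between particles, and its jumps are $-\tilde h_j$. Therefore
$$\sum_{j\in I}\tilde h_j=-\int_I\mathcal N+O(K^{4\varepsilon}),\qquad I\subset[-3K,3K].\tag{4.6}$$

Now $h_j$ equals $\tilde h_j$ minus the average of $\tilde h$ over $(2K,3K]$, and this average is $O(1+W_0)$. So (4.5) and (4.6) give (a), (b) and the bound on $\tau-j_0$. In (b), the constant is in fact $C(1+W_0)$.

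For $\Im u>0$ we have $Mg'\cdot(m-V'/2)\circ g=-\mathrm i\pi$ and $\int_{-3K}^{3K}(u-t)^{-1}dt=U'(u)-\mathrm i\pi$. Thus
$$\mathcal E(u)=Z(u+\tau-j_0)-\Big(\sum_{|j|\le3K}\frac1{u-x_j}-\int_{-3K}^{3K}\frac{dt}{u-t}\Big).$$
By (4.1) and reflection in the real axis,
$$K|\mathcal E(u)|\le C(1+W_0)(K/|\Im u|)^3\qquad\text{for }|u|=2.8K.$$
The maximum principle, applied to $(u^2-(2.8K)^2)^3\mathcal E(u)$, proves (c).

Finally, the derivative of $L(g(\tau+u))-\ell(u)$ is
$$\mathcal E(u)+\sum_{K<|j|\le3K}\frac1{u-x_j}-\int_{K<|t|<3K}\frac{dt}{u-t}.$$
By (4.1) this is $O((1+W_0)/K)$ for $|u|\le K/2$. At $u=\mathrm iK/2$, both $\ell(u)$ and $L(g(\tau+u))-L(z_0)$ are $O(1+W_0)$. This proves (2.2).

#### 4.3.2. Small gaps

Let $G_w^0$ be the event that (a)–(c) hold. By part (i), its complement has probability at most $Ce^{-cw^2}+CK^{-c}$. It remains to treat (d).

Fix $|j|\le7K/4$ and put $\gamma_j=x_{j+1}-x_j$. On $G^0_w$ there is an index $i$ with $j<i\le j+\lceil3K^{3\varepsilon}\rceil$ and $x_{i+1}-x_i\ge1/3$. Fix such an $i$, and let $\mathbf e$ be the indicator vector of $\{j+1,\dots,i\}$.

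Replace $x$ by $x+t\mathbf e$, where $0\le t\le t_0=K^{-9\varepsilon}$. Distances from the moved particles to those on their left increase. The reciprocals of their distances to the particles on their right sum to at most $CK^{6\varepsilon}$. The terms with $U$ and $\Psi$ in (4.2) change by $O(1)$, by (4.3). Hence
$$\rho_\omega(x+t\mathbf e)\ge c\,(t/\gamma_j)^\beta\rho_\omega(x).$$
So $\rho_\omega(x)$ is at most $C\gamma_j^\beta t_0^{-1-\beta}$ times the integral of $\rho_\omega$ over the line $x+\mathbb R\mathbf e$.

Integrating along these lines and summing over $i$, we obtain
$$\mathbb P(G^0_w,\ \gamma_j\le r)\le K^{C\varepsilon}r^{1+\beta}\qquad(r>0),$$
where $C$ depends only on $\beta$. Since $2\delta<\beta$, it follows that
$$\mathbb E\Big[1_{G^0_w}\sum_j\gamma_j^{-1-2\delta}\Big]\le CK^{1+C\varepsilon}.$$
Since $1+2\delta\le2$, failure of (d) implies $\sum_j\gamma_j^{-1-2\delta}\ge K^{1+\delta}$. Markov's inequality now proves (ii).

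#### 4.3.3. The block averages

By (2.1),
$$g(j_0+Ku)=g(j_0)+Kg'(j_0)(u+o(1))$$
locally uniformly in $u$. By Lemma 5.3(ii), $KZ(Ku)$ therefore converges in law, locally uniformly in the upper half-plane, to a limit depending only on $\beta$.

Let $I$ be an interval whose endpoints, divided by $K$, converge. After deforming $I$ to a semicircle, $K^{-1}\int_I\mathcal N$ becomes a linear functional of $KZ(Ku)$. The part of the semicircle below height $rK$ contributes $O(W_0r^{1-\varepsilon})$. So these integrals converge jointly, to limits depending only on $\beta$. Now (4.6) proves (iii). $\square$

## 5. Some basic lemmas

**Lemma 5.1.** *Let $\sigma_j\in[-1,1]$, and define $\hat x,\hat x'$ by (2.3). Let $f_1,\dots,f_4$ be bounded nonnegative Borel functions with bounded support. If $f_1(x)f_2(x')\le f_3(\hat x)f_4(\hat x')$ for all $x,x'$, then*
$$\int f_1\int f_2\le\int f_3\int f_4.$$

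*Proof.* We follow the usual transport argument for inequalities of this type. In dimension one, normalize so that $\int f_1=\int f_2=1$. Let $x(r)$ and $x'(r)$ be the two quantile functions, and let a dot denote $d/dr$. Then $f_1(x)\dot x=f_2(x')\dot x'=1$ almost everywhere.

The functions $\hat x$ and $\hat x'$ are increasing, and $\dot{\hat x}\,\dot{\hat x}'\ge\dot x\dot x'$. By change of variables and the Cauchy–Schwarz inequality,
$$\int f_3\int f_4\ge\Big(\int_0^1\big(f_3(\hat x)f_4(\hat x')\,\dot{\hat x}\,\dot{\hat x}'\big)^{1/2}dr\Big)^2\ge1.$$
In higher dimensions, integrate out one coordinate at a time. The one-dimensional case shows that the hypothesis is preserved at each step. $\square$

The next two lemmas use Johansson's loop equations [18], following the method of Bourgade, Mody and Pain [8]. We include proofs because the Jacobi and Laguerre potentials are singular and depend on $M$.

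Put $\tilde m=V'-m$ and $\varrho=|m-\tilde m|$. For a classical ensemble,
$$\tilde m-m=c_0\sqrt{(z-t_l)(z-t_r)}/q(z).\tag{5.1}$$
So if $x\in[t_l,t_r]$ has distance $\kappa$ from the nearer edge, then $\varrho(x+\mathrm i\eta)\asymp\sqrt{\kappa+\eta}$ for $\eta\le2$.

**Lemma 5.2.** *Let $z=x+\mathrm i\eta$ with $\eta>0$. In the classical case assume $t_l-\eta\le x\le t_r+\eta$. Then for all $k\ge1$,*
$$\|L'(z)\|_k\le\frac{C\sqrt k}{\eta+\eta^{3/2}},\qquad\|L(z)\|_k\le C\sqrt k\,\log(2+1/\eta).$$

*Proof.* Let $\psi(\lambda)=q(\lambda)/(z-\lambda)$ in the classical case, and $\psi(\lambda)=\pi\cot\pi(z-\lambda)$ on the circle. Put
$$\Pi=q(z)(s-m)(s-\tilde m)=q(z)(s^2-V's)+c_2.$$
Here $c_2$ equals $1+a+b$, $1$, $1$ and $\pi^2$ in the Jacobi, Laguerre, Hermite and circular cases respectively. For smooth symmetric $\Phi$ with bounded derivatives, integration by parts gives
$$\mathbb E\Big[\Big(\frac\beta2M^2\Pi+\Big(1-\frac\beta2\Big)\sum_j\psi'(\lambda_j)\Big)\Phi\Big]=-\mathbb E\sum_j\psi(\lambda_j)\partial_j\Phi.\tag{5.2}$$

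First let $z$ be bounded, and write $\Lambda=|s-m|$. Since $\Im V'\ge0>\Im s$, we have
$$|s-\tilde m|\ge\tfrac12\Im(\tilde m-m)\ge c\varrho.$$
The last inequality follows from (5.1) near the real axis, and from compactness elsewhere. It is trivial on the circle. Hence $|\Pi|\ge c\Lambda(\Lambda+\varrho)$.

We also have $|\psi|\le C/\eta$, $|\partial\Pi/\partial s|\le C(\Lambda+\varrho)$, and
$$\frac1M\sum_j|\psi'(\lambda_j)|+\sum_j|\partial_js|\le\frac{C|\Im s|}\eta\le\frac{C(\Lambda+\varrho)}\eta.$$
Take $\Phi=\Pi^{k-1}\bar\Pi^k$ in (5.2), and put $T=(\Lambda+\varrho)/(M\eta)$. Then
$$\mathbb E|\Pi|^{2k}\le C\,\mathbb E\big(T|\Pi|^{2k-1}+kT^2|\Pi|^{2k-2}\big).$$
By Hölder's inequality, $\|\Pi\|_{2k}\le C\sqrt k\|T\|_{2k}$. On the other hand,
$$\|\Pi\|_{2k}\ge c\|\Lambda\|_{2k}(\|\Lambda\|_{2k}+\varrho).$$
Thus $\|\Lambda\|_{2k}\le C\sqrt k/(M\eta)$.

Now let $\eta$ be large in a classical ensemble. Then $|q(s-\tilde m)|\asymp\eta$, $|\psi|\le C$, $|\psi'|\le C/\eta$ and $\sum_j|\partial_j\Pi|\le C/\eta$. The same argument gives $\|\Pi\|_{2k}\le C\sqrt k/(M\sqrt\eta)$, which is the required bound.

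On the circle, $L'$ is a function of $e^{2\pi\mathrm iz}$ that is analytic in the unit disc and vanishes at zero. So Cauchy's formula extends the bound from $\eta=1$ to large $\eta$.

The estimate for $L$ follows by integrating from $x+\mathrm i\infty$. $\square$

**Lemma 5.3.** (i) *In a classical ensemble, let $z=x+\mathrm i\eta$ with $x\in[t_l,t_r]$, $\eta\le1$ and $M\eta\sqrt{\kappa+\eta}\ge1$. Then*
$$\Big\|L(z)-\Big(\frac1\beta-\frac12\Big)\log\varrho(z)\Big\|_k\le C_k\sqrt{\log(2/\eta)}.$$

(ii) *In any of the four ensembles, let $\eta\to0$ and $M\eta\to\infty$. In the classical case, let $x\in[t_l,t_r]$ stay away from the edges. Then $\eta L'(x+\eta u)$ converges in law, locally uniformly for $\Im u>0$, to a centered Gaussian analytic function $\mathcal Z$ with*
$$\mathbb E\mathcal Z(u)\mathcal Z(u')=0,\qquad\mathbb E\mathcal Z(u)\overline{\mathcal Z(u')}=-\frac2{\beta(u-\bar u')^2}.$$

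*Proof.* We have
$$M^2\Pi=q\big(M(m-\tilde m)L'+L'^2\big),\qquad\sum_j\psi'(\lambda_j)=-q(Mm'+L'')-Mq''/2.$$
So (5.2) at a point $\zeta$ becomes
$$\mathbb E\big[(L'-\mathsf b+\mathsf e)(\zeta)\,\Phi\big]=-\mathbb E\,\mathcal D_\zeta\Phi,\tag{5.3}$$
where
$$\mathsf b=\Big(\frac2\beta-1\Big)\frac{m'+q''/(2q)}{m-\tilde m},\qquad\mathsf e=\frac{L'^2-(2/\beta-1)L''}{M(m-\tilde m)},\qquad\mathcal D_\zeta=\frac{2\sum_j\psi(\lambda_j)\partial_j}{\beta Mq(m-\tilde m)}.$$
By Lemma 5.2 and Cauchy's estimate, $\|\mathsf e(\zeta)\|_k\le C_k/(M\varrho(\zeta)(\Im\zeta)^2)$.

Extend $L$ to the lower half-plane by reflection. In the classical case a direct computation gives
$$\mathcal D_\zeta L(z')=\frac2{\beta q(\zeta)(m-\tilde m)(\zeta)}\Big(\frac{(qs)(\zeta)-(qs)(z')}{\zeta-z'}-\frac{q''}2\Big).\tag{5.4}$$
On the circle the bracket is replaced by $(s(\zeta)-s(z'))\,\pi\cot\pi(\zeta-z')$, plus a term that is locally independent of $z'$.

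To prove (i), let $\Gamma$ be the segment from $x+2\mathrm i\eta$ to $x+2\mathrm i$. On $\Gamma$,
$$\mathsf b=\Big(\frac1\beta-\frac12\Big)\frac{(m-\tilde m)'}{m-\tilde m}+O(1/\varrho).$$
Moreover, $1/\varrho$ and $\|\mathsf e\|_k$ have bounded integrals over $\Gamma$. So the variable $X_0$ inside the norm in (i) equals $-\int_\Gamma(L'-\mathsf b+\mathsf e)\,d\zeta$, up to a term bounded in every $L^k$.

Let $z'\in\{z,\bar z\}$ and $\zeta\in\Gamma$. By (5.1) and Lemma 5.2, the numerator of the difference quotient in (5.4) is $O(\varrho(\zeta))$ in $L^k$. Hence $\|\mathcal D_\zeta L(z')\|_k\le C_k/\Im\zeta$. Integrate (5.3) over $\Gamma$ with $\Phi=X_0^{k-1}\bar X_0^k$. This gives
$$\|X_0\|_{2k}^2\le C_k\|X_0\|_{2k}+C_k\log(2/\eta),$$
which proves (i).

To prove (ii), take $\zeta=x+\eta u$ and $\zeta'=x+\eta u'$. In every $L^k$, the quantities $\eta\mathsf b$, $\eta\mathsf e$, $s(\zeta')-m(x+\mathrm i0)$ and $s(\bar\zeta')-\tilde m(x+\mathrm i0)$ tend to zero, locally uniformly. Differentiating (5.4) in $z'$, we get
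$$\eta^2\mathcal D_\zeta L'(\zeta')\to0,\qquad\eta^2\mathcal D_\zeta L'(\bar\zeta')\to\frac2{\beta(u-\bar u')^2}.$$
By (5.3), the limiting joint moments satisfy Wick's recursion with the stated covariance. Tightness follows from Lemma 5.2 and Montel's theorem. $\square$

**Lemma 5.4.** *In a classical ensemble, let $x\in[t_l,t_r]$. Define $\eta$ by $M\eta\sqrt{\kappa+\eta}=1$, and put $z=x+\mathrm i\eta$. The interval $[x-\eta,x+\eta]$ has $F$-mass of order $1/M$, and for $\varsigma\in\{1,\pm\mathrm i\}$,*
$$\sup_{[x-\eta,\,x+\eta]}\Re(\varsigma L)\le\Re(\varsigma L(z))+C+C\eta|L'(z)|.$$

*Proof.* The first assertion follows from the formula for the density.

Let $t$ be a point of the interval. For $|v|\le2$ we have $\Re(\varsigma(\log(1+v)-v))\le C|v|^2$. Apply this with $v=(t-z)/(z-\lambda_j)$ and sum over $j$. The right sides add up to at most
$$CM\eta|\Im s(z)|\le C+C\eta|L'(z)|.$$
The corresponding deterministic term is $M\int_z^t(m(\zeta)-m(z))\,d\zeta$, which is $O(1)$ by (5.1). Subtracting it gives
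$$\Re\big(\varsigma(L(t)-L(z)-(t-z)L'(z))\big)\le C+C\eta|L'(z)|,$$
and the claim follows. $\square$

**Lemma 5.5 (Chhaibi, Madaule and Najnudel [9]).** *For the circular ensemble with any $\beta>0$, and for $\varsigma\in\{1,\mathrm i,-\mathrm i\}$, the random variables*
$$\sup_{x\in\mathbb R}\Re(\varsigma L(x))-\mathfrak m_M,\qquad M\ge2,$$
*form a tight family.*
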